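\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rc}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\newcommand{\LL}{\mathbf L}
\newcommand{\Ro}{\mathring R}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\sB}{\mathsf B}
\newcommand{\sG}{\mathsf G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\p}{\partial}
\newcommand{\cyc}{{\textstyle\sum'}}
\newcommand{\av}[1]{\big\llbracket #1\big\rrbracket}

\begin{document}

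\title[Stability of homogeneous expanding Ricci solitons]{Linear and dynamical stability of homogeneous expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every homogeneous expanding Ricci soliton other than the hyperbolic plane is strictly linearly stable. Einstein metrics are included. This settles a conjecture of Jablonski, Petersen, and Williams. We deduce that these metrics are dynamically stable under perturbations that are small in $L^\infty$ and bounded in $L^2$. This removes both the linear stability hypothesis and the support restriction from a theorem of Williams and Wu. For nilsolitons, $L^2$ may be replaced by $L^p$ for any finite $p\ge2$, but not by $L^\infty$. The main tools are a dimension-free bound for the connection of a solvsoliton and a Bochner inequality valid on every Lie group.
\end{abstract}

\maketitle

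\section{Introduction}

Does a Ricci flow that starts near a homogeneous soliton converge back to it? We study this question for \emph{homogeneous expanding Ricci solitons}. These are connected homogeneous Riemannian manifolds $(M^m,g_0)$ with
\begin{equation}\label{eq:soliton}
\rc(g_0)=\lambda g_0+\tfrac12\mathcal L_Xg_0
\end{equation}
for some $\lambda<0$ and some complete vector field $X$. The case $X=0$ gives the homogeneous Einstein metrics of negative scalar curvature. Such solitons model the long-time behavior of Ricci flow on three-manifolds \cite{Lott} and on homogeneous spaces \cite{BL18}. By a theorem of B\"ohm and Lafuente \cite{BL23}, each of them is isometric to an algebraic soliton on a simply connected solvable Lie group, that is, to a \emph{solvsoliton}. When the group is nilpotent, one speaks of a \emph{nilsoliton}.

Stability is well understood for symmetric spaces, through work of Schn\"urer, Schulze, and Simon \cite{SSS}, Wu \cite{Wu}, and Bamler \cite{Bam}; see also \cite{BGIM}. For expanding \emph{gradient} solitons there are theorems of Deruelle \cite{Der} and of Deruelle and Lamm \cite{DL}, with recent extensions in \cite{LT,CLL}. Homogeneous solitons are in general neither symmetric nor gradient, and much less is known about them.

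Following Guenther, Isenberg, and Knopf \cite{GIK}, we regard $g_0$ as a fixed point of the \emph{curvature-normalized Ricci--DeTurck flow}
\begin{equation}\label{eq:flow}
\p_tg=-2\rc(g)+2\lambda g+\mathcal L_Xg+\mathcal L_Wg,\qquad
W^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(g_0)^k_{ij}\big).
\end{equation}
Its linearization at $g_0$ is
\[
\p_th=\LL h:=\Delta_Lh+2\lambda h+\mathcal L_Xh,
\]
where $\Delta_L$ is the Lichnerowicz Laplacian. The soliton is \emph{strictly linearly stable} if there is $\epsilon>0$ with $(\LL h,h)\le-\epsilon\|h\|^2$ for all compactly supported symmetric $2$-tensors $h$.

The closest earlier result is due to Williams and Wu \cite{WW}. Assuming strict linear stability, they obtain dynamical stability in little H\"older spaces. For Einstein metrics their perturbations decay quickly at infinity. For other algebraic solitons the perturbations are confined to a fixed ball, and they leave open which decay condition would suffice. Our first theorem needs no stability hypothesis and concerns the Cauchy problem on all of $M$. Put
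\[
\gamma_m:=\max\Big\{\frac1{40},\frac{m-5}8\Big\}.
\]

\begin{thm}\label{thm:dyn}
Let $(M^m,g_0,\lambda,X)$ be a homogeneous expanding Ricci soliton that is not a hyperbolic plane. Let $K>0$ and
\[
2\le p<2+\tfrac12\gamma_m,\qquad 0<\omega<\tfrac2p\big(\gamma_m-2(p-2)\big)|\lambda|.
\]
There are constants $\epsilon,C_0,C_1,\dots>0$ for which the following holds.

If $h_0$ is a continuous symmetric $2$-tensor with $\|h_0\|_{L^\infty}\le\epsilon$ and $\|h_0\|_{L^p}\le K$, then \eqref{eq:flow} has a solution $g_0+h(t)$ with $h(0)=h_0$. It is continuous on $M\times[0,\infty)$, smooth for $t>0$, and satisfies
\[
\|h(t)\|_{L^p}+\|h(t)\|_{C^k}\le C_ke^{-\omega t}\|h_0\|_{L^p}\qquad(t\ge1,\ k\ge0).
\]
\end{thm}

For nilsolitons we obtain the full range of finite exponents $p\geq2$.

\begin{thm}\label{thm:nil}
If $g_0$ is a nilsoliton, then the conclusion of Theorem \ref{thm:dyn} holds for every $p\in[2,\infty)$ and every $0<\omega<\frac1p\dv X$. On the other hand, \eqref{eq:flow} has stationary solutions other than $g_0$ that are arbitrarily close to $g_0$ in $L^\infty$.
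\end{thm}

Nilpotent groups have polynomial volume growth. So for each $\delta>0$ there is $\epsilon>0$ such that the bound $|h_0(x)|\le\epsilon(1+d(x,x_0))^{-\delta}$ implies convergence, and this is false for $\delta=0$. This gives a sharp answer, on the scale of power decay, to the question of Williams and Wu for nilsolitons.

Linear stability was first verified for $\mathrm{Nil}^3$, $\mathrm{Sol}^3$, and $\mathrm{Nil}^4$ in \cite{GIK}. Jablonski, Petersen, and Williams \cite{JPW1,JPW2} proved it for all two-step nilsolitons, for several other families, and for many examples of low dimension. They also proved it for the product of any solvsoliton with a Gaussian soliton of large enough dimension. They conjectured that every algebraic soliton is strictly linearly stable \cite[Conjecture 1.8]{JPW2}. The hyperbolic plane has to be excluded, since it is only weakly stable \cite{JPW1}. We show that it is the only expanding exception.

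\begin{thm}\label{thm:lin}
Let $(M^m,g_0,\lambda,X)$ be a homogeneous expanding Ricci soliton that is not a hyperbolic plane. Then every smooth compactly supported symmetric $2$-tensor $h$ satisfies
\[
(\LL h,h)\le-\gamma_m|\lambda|\,\|h\|^2 .
\]
\end{thm}

The criterion used in \cite{JPW1,JPW2} is a pointwise curvature inequality derived from Koiso's Bochner formula \cite{Koi}, and it is known to fail for some solvsolitons \cite{JPW1}. We replace it with two ingredients. The first is the bound $|\nabla x|^2\le|\lambda||x|^2$ for left-invariant vector fields $x$ on a solvsoliton in normal form. It follows from a quartic identity in the structure constants. The second is a modification of Koiso's formula whose error term is controlled by exactly this quantity.

\begin{remark}
The coefficient $\frac18$ of $m$ in $\gamma_m$ is optimal, because a product of hyperbolic planes has spectral gap $\frac{m-2}8|\lambda|$. We do not claim that the range of $p$ in Theorem \ref{thm:dyn} is optimal, and for symmetric spaces the results of \cite{Bam} allow weaker decay. Theorem \ref{thm:dyn} admits all sufficiently small perturbations considered in \cite{WW} for homogeneous metrics, but it measures convergence in unweighted norms.
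\end{remark}

The paper is arranged as follows. Section 2 fixes notation and recalls the structure of solvsolitons. Section 3 proves Theorem \ref{thm:lin}. Section 4 gives $L^p$ estimates for the linearized flow, and Section 5 uses them to prove Theorems \ref{thm:dyn} and \ref{thm:nil}. The appendix contains the short-time theory.

\section{Preliminaries}

\subsection{Notation and conventions}
Norms, covariant derivatives, and integrals refer to $g_0$ unless we say otherwise. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$, and $(\cdot,\cdot)$ for the $L^2$ product. Tensor norms are sums over all ordered index tuples. We identify symmetric $2$-tensors with symmetric endomorphisms. If $h$ is diagonal in an orthonormal basis, with eigenvalues $h_i$, then
\[
\langle\Ro h,h\rangle=\sum_{i\ne j}\sec(e_i,e_j)h_ih_j .
\]
We set $\Lambda:=-\lambda>0$ and $\sigma:=\dv X=\mathrm{scal}(g_0)+m\Lambda$.

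Let $\mathfrak g$ be a Lie algebra with an inner product and an orthonormal basis $\{e_i\}$. Define $H\in\mathfrak g$ and symmetric operators on $\mathfrak g$ by
\begin{gather*}
\langle H,x\rangle=\tr\ad_x,\qquad \langle\sB x,y\rangle=\tr(\ad_x\ad_y),\\
\sa_{\mathfrak g}=\sum\ad_{e_i}^T\ad_{e_i},\qquad
\sbb_{\mathfrak g}=\sum\ad_{e_i}\ad_{e_i}^T,\qquad
\sG=\tfrac12\sa_{\mathfrak g}+\tfrac14\sbb_{\mathfrak g}+\tfrac12\sB .
\end{gather*}
Note that $\langle\sa_{\mathfrak g}x,y\rangle=\tr(\ad_x^T\ad_y)$. The Koszul formula gives $\langle\sG x,x\rangle=|\nabla x|^2$ for a left-invariant field $x$. A symmetric derivation $A$ commutes with $\sa_{\mathfrak g}$ and $\sbb_{\mathfrak g}$, because $[A,\ad_x]=\ad_{Ax}$.

\subsection{Structure of solvsolitons}
We use the following combination of \cite[Corollary B]{BL23} with Lauret's structure theory \cite[\S4]{Lau}. For the positivity of $D_1$, see also \cite{Heb}.

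\begin{thm}[B\"ohm--Lafuente, Lauret]\label{thm:structure}
A homogeneous expanding Ricci soliton is isometric to a simply connected Lie group with a left-invariant metric, whose Lie algebra is an orthogonal semidirect sum $\fs=\fa\ltimes\fn$ with these properties.
\begin{enumerate}
\item $\fn$ is nilpotent, and $\rc_\fn=D_1-\Lambda$ for a positive definite symmetric derivation $D_1$ of $\fn$.
\item $\fa$ is an abelian algebra of symmetric derivations of $\fn$, and $\tr(A^2)=\Lambda|A|^2$ for $A\in\fa$.
\end{enumerate}
Moreover $\rc=D-\Lambda$, where $D|_\fa=0$ and $D|_\fn=D_1-\ad_H$.
\end{thm}

The constant $\Lambda$ here is the one in \eqref{eq:soliton}. Indeed, a non-flat homogeneous soliton has $\lambda=|\rc|^2/\mathrm{scal}$, and on $\mathbb R^m$ any $\Lambda>0$ can be used.

Put $n=\dim\fn$, $r=\dim\fa\le n$, and $\tau=\tr D_1$. Let $\{A_q\}$ be an orthonormal basis of $\fa$. Write $\sa=\sa_\fn$ and $\sbb=\sbb_\fn$, and let $\mu$ be the bracket of $\fn$. For an endomorphism $E$ of $\fn$, set $\pi(E)\mu=E\mu-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$. Then \cite[\S4]{Lau}
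\begin{equation}\label{eq:moment}
\rc_\fn=\tfrac14\sbb-\tfrac12\sa,\qquad 4\tr(\rc_\fn E)=\langle\pi(E)\mu,\mu\rangle .
\end{equation}
In particular $\tr(D_1E)=\Lambda\tr E$ for every derivation $E$. Applying this to $D_1$ and $\ad_H$ gives $\tr D^2=\Lambda(\tau-|H|^2)$, so
\begin{equation}\label{eq:sigma}
\sigma=\tr D=\tau-|H|^2\ge0 .
\end{equation}

Each $A\in\fa$ preserves the eigenspaces of $D_1$, while $\ad_x$ raises the eigenvalue for $x\in\fn$. Hence $\tr(A\ad_x)=0$, and the operators $\sB$ and $\sG$ of $\fs$ preserve $\fa$ and $\fn$. On $\fn$ we have $\sa_\fs=\sa+\sum A_q^2$ and $\sbb_\fs=\sbb+2\sum A_q^2$. Therefore
\begin{equation}\label{eq:blocks}
\sB|_\fa=\sG|_\fa=\Lambda,\qquad \sB|_\fn=0,\qquad
\sG|_\fn=\tfrac12\sa+\tfrac14\sbb+\sum A_q^2 .
\end{equation}

\subsection{The normalized flow and its linearization}\label{sec:flow}
The soliton equation gives the pointwise identity
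\begin{equation}\label{eq:pointwise}
\langle\LL h,h\rangle=\langle\Delta h+2\Ro h,h\rangle+\tfrac12X|h|^2 ;
\end{equation}
see \cite[\S2]{JPW1}. Integrating,
\begin{equation}\label{eq:form}
-(\LL h,h)=\cQ(h)+\tfrac\sigma2\|h\|^2,\qquad \cQ(h):=\|\nabla h\|^2-2(\Ro h,h).
\end{equation}
By Shi's formula \cite{Shi}, and because $\mathcal L_Xg$ is linear in $g$, equation \eqref{eq:flow} for $g=g_0+h$ with $|h|\le\frac12$ reads
\begin{equation}\label{eq:error}
\p_th=\LL h+\mathcal E,\qquad |\mathcal E|\le C\big(|h||\nabla^2h|+|\nabla h|^2+|h|^2\big).
\end{equation}

The field $X$ is usually unbounded, but it can be removed. Let $\psi_t$ be its flow, and set
\begin{equation}\label{eq:unnormalize}
s=\frac{e^{2\Lambda t}-1}{2\Lambda},\qquad
\bar g(s)=e^{2\Lambda t}\psi_{-t}^*g_0,\qquad \hat g(s)=e^{2\Lambda t}\psi_{-t}^*g(t).
\end{equation}
Then $\bar g$ is a Ricci flow, and \eqref{eq:flow} becomes the Ricci--DeTurck flow for $\hat g$ with background $\bar g$. The linearized equation becomes the Lichnerowicz heat equation of $\bar g$.

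On a bounded time interval, $\bar g$ has bounded geometry of all orders. Thus the maximum principle, interior estimates, and the usual linear theory apply. We write $e^{t\LL}$ for the resulting solution operator of $\p_th=\LL h$. By the uniqueness theorem of Chen and Zhu \cite{CZ} for complete Ricci flows of bounded curvature, $\bar g$ does not depend on $X$. So in Theorems \ref{thm:dyn} and \ref{thm:nil} we may assume that $\psi_t$ is the automorphism with differential $e^{tD}$.

\section{Linear stability}

\subsection{A bound for the connection}

\begin{prop}\label{prop:G}
In the setting of Theorem \ref{thm:structure}, $\sG\le\Lambda$.
\end{prop}

\begin{proof}
By \eqref{eq:blocks} we need only consider $\fn$. Let $\{e_i\}$ be an orthonormal basis of $\fn$. The operators $\sa,\sbb,D_1,A_q$ all commute. Let $z$ be a common unit eigenvector, with eigenvalues $a,b,d,\alpha_q$. Put
\[
\alpha=\sum\alpha_q^2,\qquad A=\sum\alpha_qA_q,\qquad Z=\ad_z,\qquad J(x,y)=\langle[x,y],z\rangle .
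\]
Then $d=\Lambda+\frac14b-\frac12a$, and
\[
|Z|^2=a,\qquad |J|^2=b,\qquad Az=\alpha z,\qquad \tr A^2=\Lambda\alpha .
\]
Since $D_1>0$, we also have $Z^Tz=0$, or equivalently $J(z,\cdot)=0$.

For an endomorphism $E$, write $E\cdot J=J(E\cdot,\cdot)+J(\cdot,E\cdot)$. Thus $D_1\cdot J=dJ$ and $A\cdot J=\alpha J$. Consider three trilinear forms on $\fn$, each skew in $x,y$:
\begin{align*}
P(u;x,y)&=\big\langle Z^T[x,y]-[Z^Tx,y]-[x,Z^Ty],\,u\big\rangle,\\
T(u;x,y)&=(\ad_u^T\cdot J)(x,y),\\
V(u;x,y)&=\langle z,x\rangle\langle Ay,u\rangle-\langle z,y\rangle\langle Ax,u\rangle .
\end{align*}
We compute all their inner products.

First, $P=\pi(Z^T)\mu$ and $\pi(Z)\mu=0$. As in \cite[Lemma 4.7]{Lau}, equation \eqref{eq:moment} gives
\[
|P|^2=4\tr\big(\rc_\fn[Z,Z^T]\big)=4\tr\big([D_1,Z]Z^T\big)=4da .
\]

Next, viewing $J$ as a skew matrix, we have for every $E$
\[
|E^T\cdot J|^2=|E\cdot J|^2+2\tr\big((E^TE-EE^T)JJ^T\big).
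\]
The Jacobi identity says that $(\ad_u\cdot J)(x,y)=J(u,[x,y])$. Hence $\sum|\ad_{e_i}\cdot J|^2=\tr(\sbb JJ^T)$. Summing the last display over $E=\ad_{e_i}$, we get
\[
|T|^2=\tr\big((2\sa-\sbb)JJ^T\big)=4\tr\big((\Lambda-D_1)JJ^T\big)=4\Lambda b-2db .
\]

The Killing form of $\fn$ vanishes, so
\begin{align*}
\sum_kP(e_k;[e_k,x],y)&=\tr(Z^T\ad_y\ad_x)-\tr(Z^T\ad_x\ad_y)-\tr(\ad_{Z^Ty}\ad_x)\\
&=-\tr(Z^T\ad_{[x,y]})=-aJ(x,y).
\end{align*}
It follows that
\[
\langle P,T\rangle=2\sum_{i,j,k}P(e_k;[e_k,e_i],e_j)J(e_i,e_j)=-2ab .
\]

Finally, $|V|^2=2\tr A^2-2|Az|^2=2\alpha(\Lambda-\alpha)$. Using $Z^Tz=0$ and $[A,Z]=\alpha Z$,
\begin{align*}
\langle P,V\rangle&=2\sum_jP(Ae_j;z,e_j)=2\tr\big(A[Z^T,Z]\big)=-2\alpha a,\\
\langle T,V\rangle&=2\sum_jT(Ae_j;z,e_j)=2\sum_{i,j}J(Ae_j,e_i)J(e_i,e_j)=-\alpha b .
\end{align*}

Let $G=\frac12a+\frac14b+\alpha\ge0$ be the eigenvalue of $\sG$ on $z$. Adding these terms and substituting for $d$, we obtain
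\[
|P+T+2V|^2=8G(\Lambda-G).
\]
Hence $G\le\Lambda$.
\end{proof}

\begin{remark}
The tensor $P+T$ was suggested by the Laplacian on $\Lambda^2\fn$, which Kostant \cite{Kos} computed for nilradicals of parabolic subalgebras. The proposition bounds the structure constants independently of the dimension. Compare the dimension-dependent curvature bounds of \cite{BLS}.
\end{remark}

\subsection{A Bochner inequality on Lie groups}
In this subsection $g_0$ is any left-invariant metric on any Lie group. Fix a left-invariant orthonormal frame with $[e_i,e_j]=\sum\mu_{ij}^ke_k$. We regard tensors as matrix-valued functions. Then $\nabla_{e_i}h=e_ih+\Gamma_ih$, where each $\Gamma_i$ is a constant skew-adjoint operator.

We evaluate invariant expressions at a point in a basis that diagonalizes $h$. To each ordered triple $(i,j,k)$, with repetitions allowed, attach the numbers
\[
a=\mu_{jk}^i,\qquad b=\mu_{ki}^j,\qquad c=\mu_{ij}^k,\qquad (h_1,h_2,h_3)=(h_{ii},h_{jj},h_{kk}).
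\]
A cyclic permutation of $(i,j,k)$ permutes $(a,b,c)$ and $(1,2,3)$ cyclically. Let $\cyc$ denote the sum over these three permutations, and put $\av{f}=\frac16\sum_{i,j,k}f$. Thus $\av{\cyc f}=\frac12\sum_{i,j,k}f$. From the definitions,
\begin{equation}\label{eq:GB}
\tr(\sB h^2)=\av{-2\cyc ab\,h_3^2},\qquad
\tr(\sG h^2)=\av{\tfrac12\cyc\big(c^2+(a-b)^2\big)h_3^2}.
\end{equation}

Let $U_l=\tr(\ad_{e_l}h)$. The Koszul formula and the curvature formula \cite[7.30]{Besse} give
\begin{align*}
(\Gamma_kh)_{ij}&=\tfrac12(a+b-c)(h_1-h_2),\\
2\langle\Ro h,h\rangle&=\av{\cyc\big(-3c^2+2c(a+b)+(a-b)^2\big)h_1h_2}-2|U|^2 .
\end{align*}
The coefficient of $h_1h_2$ equals $2(a^2+b^2-c^2)-(a+b-c)^2$. Also $(a+b-c)^2+(a+c-b)^2=2a^2+2(b-c)^2$. Collecting terms,
\begin{equation}\label{eq:invariant}
|\Gamma h|^2-2\langle\Ro h,h\rangle=\av{\cyc c^2(h_1+h_2-h_3)^2}+\tr(\sB h^2)+2|U|^2 .
\end{equation}
Since $(h_1-h_2)^2\le2h_1^2+2h_2^2$, we have $|\Gamma h|^2\le4\tr(\sG h^2)$. On a solvsoliton $\sB\ge0$, so \eqref{eq:invariant} and Proposition \ref{prop:G} yield
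\begin{equation}\label{eq:Rbound}
\langle\Ro h,h\rangle\le2\Lambda|h|^2 .
\end{equation}

\begin{prop}\label{prop:bochner}
For every left-invariant metric on a Lie group and every smooth compactly supported symmetric $2$-tensor $h$,
\[
\cQ(h)\ge\tfrac14|H|^2\|h\|^2-\int\tr\Big(\big(\tfrac58\sG-\tfrac{11}{32}\sB\big)h^2\Big).
\]
\end{prop}

\begin{proof}
We have $\dv e_i=-H_i$, so the operators $\p_i=e_i-\frac12H_i$ are skew-adjoint. Since $H$ is orthogonal to all brackets, $[\p_i,\p_j]=\sum\mu_{ij}^k\p_k$. Put $Y_{ijk}=\p_ih_{jk}$ and $V_k=\sum_iY_{iik}$. As $\p_i+\Gamma_i$ is skew-adjoint,
\begin{equation}\label{eq:hardy}
\|\nabla h\|^2=\|Y+\Gamma h\|^2+\tfrac14|H|^2\|h\|^2 .
\end{equation}

Let $\theta_{ijk}=\mu_{ij}^k+\mu_{ik}^j$. Summing over repeated indices, define
\begin{align*}
N_0&=Y_{ijk}Y_{jik}-V_kV_k-\mu_{jk}^ih_{jl}Y_{ikl},\\
N_1&=\theta_{ijk}h_{jl}Y_{ikl},\\
N_2&=\theta_{ljk}\big(h_{il}Y_{ijk}+h_{jk}V_l\big).
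\end{align*}
Each has integral zero. For $N_1$ and $N_2$ this follows from the skew-adjointness of $\p_i$, together with $\theta_{ijk}=\theta_{ikj}$. For $N_0$, which is Koiso's identity written in the frame, integrate by parts and use the commutation relation.

Extend the triple notation by $(Y_1,Y_2,Y_3)=(Y_{ijk},Y_{jki},Y_{kij})$. Interchanging $i$ and $j$ fixes $Y_3$ and $b-a$, changes the sign of $c$, and swaps $h_1$ with $h_2$. Therefore
\begin{align*}
|Y+\Gamma h|^2&=|\Gamma h|^2+\av{\cyc\big(2Y_3^2+2(a+b-c)(h_1-h_2)Y_3\big)},\\
N_0&=\av{\cyc\big(2Y_1Y_2-c(h_1-h_2)Y_3\big)}-|V|^2,\\
N_1&=\av{\cyc(b-a)(h_1+h_2)Y_3},\\
N_2&=\av{\cyc2(b-a)h_3Y_3}+2\langle U,V\rangle .
\end{align*}
Set
\[
\Psi=|Y+\Gamma h|^2-2\langle\Ro h,h\rangle-N_0-\tfrac14N_1+\tfrac{11}8N_2 .
\]
By \eqref{eq:hardy}, $\cQ(h)=\frac14|H|^2\|h\|^2+\int\Psi$. By \eqref{eq:invariant},
\begin{align*}
\Psi={}&\av{\cyc\big(2Y_3^2-2Y_1Y_2+\tfrac14\ell_3Y_3+c^2(h_1+h_2-h_3)^2-2ab\,h_3^2\big)}\\
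&+|V|^2+\tfrac{11}4\langle U,V\rangle+2|U|^2,
\end{align*}
where
\[
\ell_3=a(9h_1-7h_2-11h_3)+b(7h_1-9h_2+11h_3)-4c(h_1-h_2).
\]

The terms in $U$ and $V$ have nonnegative sum, because $(11/8)^2<2$. The coefficients in $\Psi$ were chosen so that $\cyc\ell_3=0$. With $\bar Y_i=Y_i-\frac13(Y_1+Y_2+Y_3)$, we therefore have
\[
\cyc\big(2Y_3^2-2Y_1Y_2+\tfrac14\ell_3Y_3\big)=\cyc\big(3\bar Y_3^2+\tfrac14\ell_3\bar Y_3\big)\ge-\tfrac1{192}\cyc\ell_3^2 .
\]
Together with \eqref{eq:GB}, this gives
\[
\Psi+\tr\Big(\big(\tfrac58\sG-\tfrac{11}{32}\sB\big)h^2\Big)\ge\tfrac1{32}\av{\Phi},
\]
where
\begin{align*}
\Phi={}&\cyc\Big(32c^2(h_1+h_2-h_3)^2-62ab\,h_3^2-\tfrac16\ell_3^2\Big)\\
&+10(a^2+b^2+c^2)(h_1^2+h_2^2+h_3^2).
\end{align*}

It remains to show that the polynomial $\Phi$ is nonnegative. In fact
\begin{equation}\label{eq:sos}
4\Phi=9S_1+S_2+13S_3+2S_4+6S_5+4S_6,
\end{equation}
where
\begin{align*}
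S_1&=\big(\cyc c(h_1+h_2-2h_3)\big)^2,& S_2&=\cyc c^2(h_1+h_2-2h_3)^2,\\
S_3&=\cyc\big(a(h_2+h_3)-b(h_1+h_3)\big)^2,& S_4&=\cyc(a-b)^2h_3^2,\\
S_5&=\cyc\big((ah_1-bh_3)^2+(bh_2-ah_3)^2\big),& S_6&=\cyc(ah_1-bh_2)^2 .
\end{align*}
To check this, write each polynomial as $\cyc(c^2F+abF')$. The table lists the coefficients of $F$ and $F'$ in the basis $h_1^2+h_2^2$, $h_3^2$, $h_1h_2$, $h_3(h_1+h_2)$.
\[
\begin{array}{c|rrrr|rrrr}
 &\multicolumn{4}{c|}{F}&\multicolumn{4}{c}{F'}\\ \hline
\frac16\cyc\ell_3^2&31&27&46&-54&9&-59&-14&14\\
\Phi&11&15&18&-10&-9&-3&14&-14\\ \hline
S_1&1&4&2&-4&-4&2&10&-2\\
S_2&1&4&2&-4&0&0&0&0\\
S_3&2&0&4&0&0&-2&-2&-2\\
S_4&1&0&0&0&0&-2&0&0\\
S_5&1&2&0&0&0&0&0&-2\\
S_6&0&2&0&0&0&0&-2&0
\end{array}
\]
Comparing columns proves \eqref{eq:sos}.
\end{proof}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Propositions \ref{prop:G} and \ref{prop:bochner}, with \eqref{eq:sigma}, \eqref{eq:blocks}, and \eqref{eq:form}, give
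\begin{equation}\label{eq:gap}
-(\LL h,h)\ge\big(\tfrac14|H|^2+\tfrac12\sigma-\tfrac58\Lambda\big)\|h\|^2\ge\big(\tfrac14\tau-\tfrac58\Lambda\big)\|h\|^2 .
\end{equation}
We have $\tr\sa=\tr\sbb=|\mu|^2$. Tracing $\sG|_\fn\le\Lambda$ thus gives $\frac34|\mu|^2+r\Lambda\le n\Lambda$. Since $r\le n$,
\[
\tau=n\Lambda-\tfrac14|\mu|^2\ge\frac{2n+r}3\Lambda\ge\frac m2\Lambda .
\]

If $n\ge4$, this also shows $\tau\ge\frac83\Lambda$. If $n=3$, then either $\fn$ is abelian and $\tau=3\Lambda$, or $\fn$ is the Heisenberg algebra. In the latter case $D_1=\frac23\Lambda\,\mathrm{diag}(1,1,2)$ and $\tau=\frac83\Lambda$. So for $n\ge3$ the constant in \eqref{eq:gap} is at least $\max\{\frac1{24},\frac{m-5}8\}\Lambda\ge\gamma_m\Lambda$.

Now let $n\le2$. Then $\fn$ is abelian, $\tau=n\Lambda$, and $\gamma_m=\frac1{40}$. If $r=0$, the metric is flat and \eqref{eq:form} gives the gap $\frac n2\Lambda$. If $n=r=1$, it is a hyperbolic plane. Two cases remain.

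Suppose $(n,r)=(2,1)$. Let $A_1$ have eigenvalues $\alpha_1,\alpha_2$ with $|\alpha_1|\ge|\alpha_2|$. Then $\alpha_1^2+\alpha_2^2=\Lambda$ and
\[
\tfrac14|H|^2+\tfrac12\sigma=\tfrac34\Lambda-\tfrac12\alpha_1\alpha_2 .
\]
The operator $\frac58\sG-\frac{11}{32}\sB$ has eigenvalues $\frac58\alpha_1^2$, $\frac58\alpha_2^2$, and $\frac9{32}\Lambda$, of which the first is the largest. From $\frac12\alpha_1\alpha_2\le\frac1{10}\alpha_1^2+\frac58\alpha_2^2$ we get $\frac58\alpha_1^2+\frac12\alpha_1\alpha_2\le\frac{29}{40}\Lambda$. So Proposition \ref{prop:bochner} gives the gap $\frac1{40}\Lambda$.

Suppose $(n,r)=(2,2)$. Then $M$ is a product of two hyperbolic planes of curvature $-\Lambda$. On each factor, Koiso's formula \cite[\S2]{JPW1} gives
\[
\cQ(h)\ge-(\Ro h+\rc\circ h,h)=\Lambda\|\tr h\|^2\ge0,
\]
and the spectrum of the scalar Laplacian begins at $\frac14\Lambda$. The splitting $S^2T_1\oplus S^2T_2\oplus(T_1\otimes T_2)$ is parallel and is preserved by $\Ro$, which vanishes on the last summand. On each summand, therefore, the derivatives along one factor together with the curvature term contribute a nonnegative amount to $\cQ$. By Kato's inequality, the derivatives along the other factor contribute at least $\frac14\Lambda\|h\|^2$.
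\end{proof}

\section{The linearized flow in $L^p$}

\subsection{General solvsolitons}

\begin{prop}\label{prop:Lp}
Under the hypotheses of Theorem \ref{thm:lin}, for $2\le p<\infty$,
\[
\|e^{t\LL}\|_{L^p\to L^p}\le C\exp\Big(-\tfrac2p\big(\gamma_m-2(p-2)\big)\Lambda t\Big).
\]
\end{prop}

\begin{proof}
By \eqref{eq:unnormalize} and linear theory, a solution with data in $C_c^\infty$ stays in every Sobolev space $H^k$, and
\[
\tfrac d{dt}\|h\|^2=-2\cQ(h)-\sigma\|h\|^2 .
\]
Theorem \ref{thm:lin} bounds the right side for $h\in H^1$ by density. Hence $\|e^{t\LL}\|_{L^2\to L^2}\le e^{-\gamma_m\Lambda t}$.

By \eqref{eq:pointwise} and \eqref{eq:Rbound},
\begin{equation}\label{eq:sub}
(\p_t-X-\Delta)|h|^2\le8\Lambda|h|^2 .
\end{equation}
Hence $\|e^{t\LL}\|_{L^\infty\to L^\infty}\le e^{4\Lambda t}$. The Riesz--Thorin theorem finishes the proof.
\end{proof}

\subsection{Nilsolitons}
Now let $M=N$ be a nilsoliton. Choose an orthonormal basis with $De_i=d_ie_i$ and $0<d_1\le\dots\le d_m$. In this frame $\mathcal L_Xh=Xh+Dh+hD$, where $X$ acts on components. So
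\[
\LL h=\sum(e_i+\Gamma_i)^2h+2\Ro h+Xh .
\]
Writing the components as $h(t)=f(t)\circ\psi_t$ turns $\p_th=\LL h$ into the left-invariant system
\begin{equation}\label{eq:f}
\p_tf=\sum_i\big(e^{td_i}e_i+\Gamma_i\big)^2f+2\Ro f .
\end{equation}

The idea is that each nonzero central frequency is eventually damped. Before that happens, it behaves like the zero frequency, which lives on a quotient group.

\begin{lemma}\label{lem:L2}
For every $\delta>0$, $\|e^{t\LL}\|_{L^2\to L^2}\le C_\delta e^{(\delta-\sigma/2)t}$.
\end{lemma}

\begin{proof}
The span $I_j$ of $e_{j+1},\dots,e_m$ is a $D$-invariant ideal, and $e_j$ is central in the Lie algebra of $N_j=N/\exp I_j$. System \eqref{eq:f} descends to $N_j$. Let $\cU_j(t,s)$ be its evolution operator on complex matrix-valued functions in $L^2(N_j)$. Since $\|f\circ\psi_t\|=e^{-\sigma t/2}\|f\|$ on $N=N_m$, it suffices to prove, by induction on $j$, that
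\[
\|\cU_j(t,0)\|\le C_\delta e^{\delta t}\quad\text{for every }\delta>0 .
\]

Put $Y_i=e^{td_i}e_if$. As $\sB=0$, the right side of \eqref{eq:invariant} is nonnegative. Hence there is a constant $c_0$ with
\begin{equation}\label{eq:energy}
\tfrac12\tfrac d{dt}\|f\|^2\le-\|Y\|^2+c_0\|Y\|\,\|f\|\le\tfrac14c_0^2\|f\|^2 .
\end{equation}
For $j=0$ we have $Y=0$, and the assertion follows.

Assume it for $j-1$, and fix $\delta>0$. Choose $T>0$ with $\|\cU_{j-1}(T,0)\|<e^{\delta T}$. Let $\Pi$ be the spectral measure of $-\sqrt{-1}\,e_j$ on $L^2(N_j)$. It commutes with $\cU_j$, and $\Pi(\{0\})=0$. We claim that, for some $\eta>0$,
\begin{equation}\label{eq:low}
\|\cU_j(T,0)\,\Pi([-\eta,\eta])\|\le e^{\delta T}.
\end{equation}

Let $R$ be the right regular representation of $N_j$. By left invariance, $\cU_j(T,0)=\int\mathcal K(y)\otimes R_y\,dy$ for a matrix-valued kernel $\mathcal K$. This kernel is integrable, since $\cU_j(T,0)$ is bounded on $L^\infty$. By uniqueness of bounded solutions, the same formula with the regular representation of $N_{j-1}$ gives $\cU_{j-1}(T,0)$.

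If \eqref{eq:low} fails for all $\eta$, there are unit vectors $f_\nu$ in the range of $\Pi([-1/\nu,1/\nu])$ with $\|\cU_j(T,0)f_\nu\|>e^{\delta T}$. Their components $f_\nu^\alpha$ define matrix-valued positive definite functions
\[
\phi_\nu^{\alpha\beta}(y)=(R_yf_\nu^\alpha,f_\nu^\beta).
\]
The number $\|\cU_j(T,0)f_\nu\|^2$ is the pairing of $\phi_\nu$ with an $L^1$ function that does not depend on $\nu$. Moreover $|\phi_\nu(y\exp(se_j))-\phi_\nu(y)|\le C|s|/\nu$. So a subsequence converges weak-$*$ in $L^\infty$ to a positive definite function $\phi$ that descends to $N_{j-1}$.

By the GNS construction, $\phi^{\alpha\beta}(y)=\langle\varrho(y)v^\alpha,v^\beta\rangle$ for a unitary representation $\varrho$ of $N_{j-1}$ and vectors with $\sum|v^\alpha|^2\le1$. It follows that
\[
\Big\|\int\mathcal K(y)\otimes\varrho(y)\,dy\Big\|\ge e^{\delta T}.
\]
But $N_{j-1}$ is amenable, so $\varrho$ is weakly contained in its regular representation, by the Hulanicki--Reiter theorem \cite[Appendix G]{BHV}. The norm on the left is then at most $\|\cU_{j-1}(T,0)\|<e^{\delta T}$. This contradiction proves \eqref{eq:low}.

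Conjugating \eqref{eq:low} by $\psi_s$ shows that $\cU_j(s+T,s)$ has norm at most $e^{\delta T}$ on frequencies $|\xi|\le\eta e^{-sd_j}$. Divide $\mathbb R\setminus\{0\}$ into the sets
\[
\Omega_0=\{|\xi|>\eta\},\qquad
\Omega_l=\{\eta e^{-lTd_j}<|\xi|\le\eta e^{-(l-1)Td_j}\}\quad(l\ge1).
\]
Choose $T_1\ge0$ with $\eta e^{T_1d_j}\ge c_0$, and let $f$ be a solution in the range of $\Pi(\Omega_l)$. On each of the first $l$ time intervals of length $T$, its norm grows by a factor of at most $e^{\delta T}$. For $t\ge lT+T_1$ we have $\|Y\|\ge\|Y_j\|\ge c_0\|f\|$, so the norm does not increase, by \eqref{eq:energy}.

For any $t$, the part of $[0,t]$ not covered by these two estimates has length at most $T+T_1$. On that part we use the last bound in \eqref{eq:energy}. Thus $\|f(t)\|\le Ce^{\delta t}\|f(0)\|$, with $C$ independent of $l$. The ranges of the $\Pi(\Omega_l)$ are orthogonal and invariant, so the induction is complete.
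\end{proof}

\begin{prop}\label{prop:nilLp}
On a nilsoliton, for $2\le p\le\infty$ and $\delta>0$,
\[
\|e^{t\LL}\|_{L^p\to L^p}\le C_\delta e^{(\delta-\sigma/p)t}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:L2} and interpolation, it is enough to treat $p=\infty$ and $t\ge1$. Since \eqref{eq:f} is left-invariant, we need only bound $e^{t\LL}h$ at the identity $e$, for $h\in C_c^\infty$ with $|h|\le1$.

Convolving $d(e,\cdot)$ on the right with a bump function gives a smooth function $\rho$ such that $\rho-d(e,\cdot)$, $e_i\rho$, and $e_ie_k\rho$ are bounded. For $0\le s\le t$, put $\rho_s=\rho\circ\psi_{s-t}$. Then $(\p_s-X)\rho_s=0$. Because $D>0$, the functions $|\nabla\rho_s|$ and $|\Delta\rho_s|$ are bounded independently of $s$ and $t$. So there is a constant $c_1$ such that $w=\exp(\rho_s-R+c_1s)$ satisfies
\[
(\p_s-X-\Delta)w\ge8\Lambda w
\]
for every real $R$. Take $R=c_1t$.

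With a cutoff function, write $h=h'+h''$, where $|h'|,|h''|\le1$, the support of $h'$ lies in $\{\rho_0\le R+1\}$, and the support of $h''$ lies in $\{\rho_0\ge R\}$. By \eqref{eq:sub} and the maximum principle,
\[
|e^{t\LL}h''|^2(e)\le w(e,t)=e^{\rho(e)} .
\]
The support of $h'$ lies in $\psi_t(\{\rho\le R+1\})$. By polynomial volume growth, $\|h'\|\le C(1+t)^Ce^{\sigma t/2}$. Interior estimates and Lemma \ref{lem:L2} now give
\[
\|e^{t\LL}h'\|_\infty\le C\|e^{(t-1)\LL}h'\|\le C_\delta(1+t)^Ce^{\delta t}.
\]
Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{Dynamical stability}

\begin{prop}\label{prop:nonlinear}
Let $g_0$ be a homogeneous expanding Ricci soliton, and let $2\le p<\infty$. Suppose that $\|e^{t\LL}\|_{L^p\to L^p}\le Ae^{-\omega't}$ for all $t\ge0$. Then the conclusion of Theorem \ref{thm:dyn} holds for this $p$, every $K>0$, and every $0<\omega<\omega'$.
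\end{prop}

\begin{proof}
Let $\epsilon_1$ be as in Lemma \ref{lem:short}, and let $\eta\in(0,\epsilon_1)$ be a constant to be chosen. Start with the solution given by that lemma, and extend it by restarting at positive times. The uniqueness statement in the lemma shows that the extension is smooth for $t>0$.

Let $[0,T)$ be the maximal interval on which the solution exists and $\|h(t)\|_\infty<\eta$. The function $\|h(t)\|_\infty$ is continuous for $t>0$. Given any $T_0\ge1$, iterating part (a) of the lemma shows that $T>T_0$ once $\epsilon$ is small enough. Part (b) shows that $\|h(t)\|_p$ is bounded on bounded subintervals of $[0,T)$.

For $1\le t<T$, part (a), applied from time $t-\frac12$, gives $\|h(t)\|_{C^2}\le C\eta$. Let $\chi$ be a compactly supported cutoff function with $0\le\chi\le1$. Integration by parts gives
\[
\int\chi^{2p}|\nabla h|^{2p}\le C\int|h|\big(|\nabla^2h|+|\nabla h||\nabla\chi|\big)\big(\chi|\nabla h|\big)^{2p-2}.
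\]
Apply H\"older's inequality, and let $\chi\to1$ with $\|\nabla\chi\|_\infty\to0$. This gives
\[
\|\nabla h\|_{2p}^2\le C\|h\|_p\|\nabla^2h\|_\infty .
\]
So the error term in \eqref{eq:error} satisfies $\|\mathcal E(t)\|_p\le C\eta\|h(t)\|_p$ for $1\le t<T$.

Both $h$ and $\mathcal E$ are bounded, so Duhamel's formula applies:
\[
\|h(t)\|_p\le Ae^{-\omega'(t-1)}\|h(1)\|_p+CA\eta\int_1^te^{-\omega'(t-u)}\|h(u)\|_p\,du .
\]
Fix $\eta$ with $CA\eta\le\omega'-\omega$. Gr\"onwall's inequality and part (b) give $\|h(t)\|_p\le Ce^{-\omega t}\|h_0\|_p$ on $[0,T)$. Part (c), applied from time $t-\frac12$, then gives
\[
\|h(t)\|_{C^k}\le C_ke^{-\omega t}\|h_0\|_p\qquad(1\le t<T).
\]

These constants do not depend on $T$, $T_0$, or $\epsilon$. Choose $T_0$ with $C_0Ke^{-\omega T_0}\le\eta/2$, and then choose $\epsilon$ so that $T>T_0$. We get $\|h(t)\|_\infty\le\eta/2$ on $[T_0,T)$. Hence $T=\infty$.
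\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
Combine Propositions \ref{prop:Lp} and \ref{prop:nonlinear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
The first assertion follows from Propositions \ref{prop:nilLp} and \ref{prop:nonlinear}.

For the second, let $g=\psi_u^*g_0$ with $u\ne0$ small. This is a left-invariant metric, close to $g_0$ and different from it. Since $\psi_u$ preserves $X$, the metric $g$ satisfies \eqref{eq:soliton} with the same $\lambda$ and $X$. The eigenvectors $e_i$ of $D$ form an orthogonal frame for both metrics. Since $D>0$, each $[e_i,e_k]$ is orthogonal to $e_i$, so $\nabla_{e_i}e_i=0$ for both metrics. Therefore $W=0$, and $g$ is a stationary solution of \eqref{eq:flow}.
\end{proof}

\appendix

\section{Short-time existence}

The following lemma adapts results of Shi \cite{Shi} and Simon \cite{Sim} to a moving background. The method is theirs.

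\begin{lemma}\label{lem:short}
Let $g_0$ be a homogeneous expanding Ricci soliton. There is $\epsilon_1>0$ with the following property. For each continuous $h_0$ with $\|h_0\|_\infty\le\epsilon_1$, equation \eqref{eq:flow} has a solution $g_0+h$ with $h(0)=h_0$ that is continuous on $M\times[0,1]$ and smooth for $t>0$. For $k\ge0$ and $2\le p<\infty$, it satisfies
\begin{itemize}
\item[(a)] $t^{k/2}\|\nabla^kh(t)\|_\infty\le C(k)\|h_0\|_\infty$;
\item[(b)] $\|h(t)\|_p\le C(p)\|h_0\|_p$;
\item[(c)] $\|h(t)\|_{C^k}\le C(k,p)\|h_0\|_p$ for $\frac12\le t\le1$.
\end{itemize}
If $h_0$ is smooth with all derivatives bounded, then so is $h(t)$, uniformly in $t$, and $h$ is the only solution with this property.
\end{lemma}

\begin{proof}
We use \eqref{eq:unnormalize}, writing $h=\hat g-\bar g$ and taking norms and derivatives with respect to $\bar g(s)$. The time $s$ ranges over a fixed bounded interval. With $\Box=\p_s-\hat g^{ab}\nabla_a\nabla_b$, the equation is
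\begin{equation}\label{eq:rdt}
\Box h=\Rm*h+\nabla h*\nabla h,
\end{equation}
where the contractions have coefficients that depend smoothly on $h$. As long as $|h|$ stays below a small fixed constant,
\begin{equation}\label{eq:bernstein}
\Box|h|^2\le-|\nabla h|^2+C|h|^2,\qquad
\Box|\nabla h|^2\le C\big(|\nabla h|^4+|\nabla h|^2+|h|^2\big).
\end{equation}

\emph{Smooth data.} Suppose that all derivatives of $h_0$ are bounded, and put $\epsilon=\|h_0\|_\infty$. Standard parabolic theory in bounded geometry gives a unique short-time solution with bounded derivatives. The first inequality in \eqref{eq:bernstein} gives $|h|\le C\epsilon$.

As long as $s|\nabla h|^2\le1$, the two inequalities give
\[
\Box\big(s|\nabla h|^2+C'|h|^2\big)\le C\epsilon^2
\]
for a large constant $C'$. Hence $s|\nabla h|^2\le C\epsilon^2\le\frac12$ if $\epsilon_1$ is small. By continuity, this bound holds as long as the solution exists.

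The principal part of \eqref{eq:rdt} is scalar. So the interior $W^{2,q}$ and Schauder estimates, on the scale $\sqrt s$, give (a) for all $k$. In particular, the solution exists on the whole interval.

For (b), let $\chi=\exp(-\beta(d(x_0,\cdot)-R)_+)$, with $\beta$ fixed and so large that $\chi$ is integrable. By \eqref{eq:bernstein} and convexity,
\[
\Box|h|^p\le\tfrac p2|h|^{p-2}\big(-|\nabla h|^2+C|h|^2\big).
\]
Integration by parts gives
\[
\int\chi\,\hat g^{ab}\nabla_a\nabla_b|h|^p\le Cp\int\chi|h|^{p-1}\big(|\nabla h|^2+\beta|\nabla h|\big).
\]
For small $\epsilon_1$, the negative gradient term absorbs the gradient terms on the right. We obtain $\frac d{ds}\int\chi|h|^p\le C\int\chi|h|^p$, with $C$ independent of $R$. Integrating and letting $R\to\infty$ proves (b).

For $t\ge\frac14$, part (a) shows that \eqref{eq:rdt} is a homogeneous linear parabolic system for $h$, whose coefficients are bounded together with all their derivatives. Its interior estimates and (b) give (c).

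\emph{Continuous data.} By cutting off and mollifying in a left-invariant frame, choose $h_0^\nu\in C_c^\infty$ that converge locally uniformly to $h_0$ and satisfy $\|h_0^\nu\|_q\le2\|h_0\|_q$ for $2\le q\le\infty$. After halving $\epsilon_1$, we may apply the first part to them. A subsequence of the solutions $h^\nu$ converges smoothly for $s>0$, and the limit satisfies (a)--(c).

It remains to prove continuity at $s=0$. Fix $x_0$ and $\delta>0$. Choose $v\in C_c^\infty$ with $|v|\le2\epsilon_1$ such that $|h_0^\nu-v|\le\delta$ on a neighborhood $\mathcal O$ of $x_0$ for all large $\nu$. From \eqref{eq:rdt} we get $\Box|h^\nu-v|^2\le C(v)$. Let $\zeta\ge0$ be smooth with bounded derivatives, equal to $0$ near $x_0$ and to $1$ outside $\mathcal O$. The maximum principle gives
\[
|h^\nu-v|^2\le\delta^2+\zeta+C(v,\zeta)s
\]
for all large $\nu$. Passing to the limit proves continuity at $(x_0,0)$.
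\end{proof}

\end{document}
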